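# Minimax Noisy Sorting in Polynomial Time via Bounded Anti-symmetric Kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ranking of $n$ items from noisy pairwise comparisons. Each pair is compared once with probability $p$, and the better item wins with probability at least $1/2+\lambda$. The winning probabilities are otherwise arbitrary. The minimax risk in Kendall's tau distance is of order $\{n/(p\lambda^2)\}\wedge n^2$, and Mao, Weed and Rigollet left open whether it can be attained efficiently. We give a polynomial-time estimator that attains this rate for all $n$, $p$ and $\lambda$, with no logarithmic loss and without knowing $\lambda$. One step of the construction uses a bounded anti-symmetric kernel, as in robust change point testing. Each cut of the true order is treated as a two-sample problem with an unknown split. A bounded kernel is learned by convex programming, and its anti-symmetry cancels the within-sample terms, so that its row sums locate the split. A second convex program makes the errors summable over a sequence of shrinking windows. Extensions to adversarially modified comparisons, vanishing margins and sampling with replacement are given.

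## 1. Introduction

Rankings are inferred from pairwise comparisons in tournaments, preference surveys and crowdsourcing [1, 14, 16]. This paper studies the general noisy sorting model, which assumes only that the better item is favored in each comparison. Let $\pi^*$ be an unknown permutation of $[n]=\{1,\dots,n\}$, where a larger rank $\pi^*(i)$ means a better item. Each pair is compared independently with probability $p$, and $i$ then beats $j$ with probability $M_{ij}=1-M_{ji}$, where

$$
M_{ij}\ge \tfrac12+\lambda\quad\text{whenever }\pi^*(i)>\pi^*(j). \tag{1.1}
$$

We record $Y_{ij}=-Y_{ji}=1$ if $i$ beats $j$, and $Y_{ij}=0$ if the pair is not compared. The loss of an estimator $\hat\pi$ is Kendall's tau distance $d_K(\hat\pi,\pi^*)$, the number of pairs that the two permutations order differently.

For $\lambda$ bounded away from $1/2$, Mao, Weed and Rigollet [14] showed that the minimax risk is of order

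$$
\frac{n}{p\lambda^2}\wedge n^2. \tag{1.2}
$$

Their optimal estimator searches over exponentially many permutations. They left open whether model (1.1) has a statistical-computational gap. We show that it has none.

One step of our proof uses a cancellation from the change point test of Yu and Chen [19], which rests on two observations. First, when an *anti-symmetric* kernel is summed over pairs, the within-sample terms cancel and the between-sample signal remains, wherever the unknown split lies. Second, replacing the linear kernel by a *bounded* one, such as the sign kernel, keeps this signal and protects it against arbitrary noise distributions.

In ranking, the first observation becomes an exact identity. Let $h_{ij}=-h_{ji}$ be a kernel on a set $V$ of items, with scores $g_i=\sum_{j\in V}h_{ij}$. Then

$$
\sum_{i\in S}g_i=\sum_{i\in S}\sum_{j\in V\setminus S}h_{ij}\qquad\text{for every }S\subset V. \tag{1.3}
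$$

Thus one pass over the pairs yields the two-sample statistics of all splits at once.

The natural choice $h=Y$ ranks the items by wins minus losses. Like the linear kernel in [19], it is not robust. Take three equal groups of strong, middle and weak items. Let every margin equal $\lambda<1/10$, except that middle items always beat weak ones. Then every middle item has a larger expected score than every strong item, and the Kendall error is of order $n^2$.

The second observation has an analogue in the kernel $h_{ij}=\operatorname{sign}(\mathbb EY_{ij})$, which ignores the sizes of the margins. This kernel is not observed, but (1.3) shows that much less is needed. Suppose that $|h_{ij}|\le1$ and that the right side of (1.3) is near its largest possible value $|S||V\setminus S|$ at a true split. Then the items with the largest scores must nearly coincide with $S$. We find such a kernel by convex programming and then sharpen the resulting splits until they reach the rate (1.2).

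### 1.1. Literature review and our contribution

Braverman and Mossel [1] treated complete observations, $p=1$. For fixed $\lambda$, their algorithm has error $O(n)$ and runs in time $n^{O(\lambda^{-4})}$, which is not polynomial when $\lambda\to0$. Geissmann et al. [6] obtained time $O(n\log n)$ for $p=1$ and a small constant error probability. Makarychev, Makarychev and Vijayaraghavan [13] approximated the feedback arc set objective in a semi-random model on general graphs, within a factor $1+\delta$ and an additive term. That objective is typically of order $pn^2$ here, so their guarantee does not give (1.2).

For partial observations, the multistage algorithm of [14] attains (1.2) up to logarithmic factors. Its analysis requires sampling with replacement and *equality* in (1.1), with $\lambda$ a constant. Graf, Carpentier and Verzelen [7] estimate level sets at the minimax rate up to a factor $\log^{5/2}n$. Their result allows unequal margins, provided that $M$ is monotone in both indices after sorting. Such monotonicity also underlies the methods of [12, 15, 16], because it orders the expected partial row sums of $Y$. The example above shows that this can fail under (1.1).

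Our estimator attains (1.2) up to an absolute constant over the entire model, from at most one comparison per pair. Its running time is a fixed polynomial in $n$. To the best of our knowledge, the absence of logarithmic factors for general $p$ and $\lambda$ is new even when all margins are equal. We also recover each top set with $O(1/(p\lambda^2))$ expected errors.

Besides the cancellation from [19], several ingredients have precedents. Sorting by scores is analyzed in [2], and the score inequality that we use goes back to Landau [9]. Norm relaxations of orderings appear in [8], and the resistance of semidefinite programs to helpful adversaries in [4]. Our second program adapts the resilience argument of robust mean estimation [17]. Shrinking windows are used in [5, 14], and the adaptation step is Lepski's method [11].

Section 2 describes the procedure. Section 3 gives the risk bound and a matching lower bound, and Section 4 contains extensions. All proofs are in the Appendix.

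### 1.2. Notation

For a vector $x$ and a matrix $P$, write $x(A)=\sum_{i\in A}x_i$ and $P(A,A')=\sum_{i\in A,j\in A'}P_{ij}$, and let $P_{A\times A'}$ be the corresponding submatrix. The operator and nuclear norms are $\|\cdot\|$ and $\|\cdot\|_*$. The symbol $\circ$ denotes the entrywise product, $\ge$ the entrywise order, and $\succeq$ the semidefinite order. The indicator vector of $A$ is $\mathbf 1_A$, and $\triangle$ is the symmetric difference. An interval $(a,b]$ means its intersection with $[n]$. The letter $C$ denotes absolute constants that may change between occurrences, while $K,C_0,C_1,C_2$ are fixed absolute constants. Ties are broken arbitrarily.

## 2. Ranking procedure

We estimate each top set $S_t=\{i:\pi^*(i)>t\}$ separately. For a given $t$, we keep a set $V$ of undecided items and shrink it repeatedly by means of two convex programs. In both programs, $\tau$ is a bound on the operator norm of the noise.

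The first program learns the kernel. Given an integer $\kappa\ge1$, maximize $P(V,V)$ over $P,\Xi\in\mathbb R^{V\times V}$ subject to

$$
\begin{gathered}
P_{ij}\ge0,\qquad P_{ii}=0,\qquad P_{ij}+P_{ji}\le1,\qquad \|P\|_*\le\kappa|V|,\\
P\circ Y_{V\times V}+\Xi\ge0,\qquad \|\Xi\|\le\kappa\tau .
\end{gathered}\tag{2.1}
$$

Set $h=P-P^\top$ and $g_i=\sum_{j\in V}h_{ij}$. Here $P_{ij}$ is the weight given to the claim that $i$ is better than $j$. The second line says that no weighted two-sample statistic contradicts these claims by more than the noise level. The objective does not involve $Y$, so large margins on some pairs cannot compensate for errors on others.

The second program compares items with a reference set $R\subset V$, of which up to $\rho$ members may be wrongly placed. For $\sigma\in\{-1,1\}$, let $\mathcal C(\sigma,R)$ be the set of $x\in[0,1]^V$ for which there are $Q,\Xi\in\mathbb R^{V\times R}$ and symmetric matrices $U,Z$ with

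$$
\begin{gathered}
\sigma(x_i-Q_{ij})Y_{ij}+\Xi_{ij}\ge0,\qquad 0\le Q_{ij}\le x_i,\qquad \sum_{j\in R}Q_{ij}\le\rho x_i,\\
\Xi\mathbf 1_R=0,\qquad \Xi\Xi^\top\preceq\tau^2\operatorname{diag}(x),\\
\begin{pmatrix}U&Q\\Q^\top&Z\end{pmatrix}\succeq0,\qquad U_{ii}\le x_i,\qquad \operatorname{tr}Z\le\rho .
\end{gathered}\tag{2.2}
$$

For $\sigma=1$, this certifies that the items selected by $x$ are better than those in $R$, after $Q$ has discarded a few references. For $\sigma=-1$, it certifies that they are worse. By the Schur complement, all these constraints are semidefinite. Given a lower and an upper reference set $R^-$ and $R^+$, we solve

$$
\max\big\{x(V)+y(V):\ x\in\mathcal C(1,R^-),\ y\in\mathcal C(-1,R^+),\ x+y\le\mathbf 1_V\big\}. \tag{2.3}
$$

Both programs have compact feasible sets that contain zero.

Let $K=8^{10}$ and let $\bar m$ be the smallest power of $K$ with $\bar m\ge n$. The constants $C_0$ and $C_1$ are specified in the Appendix.

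**Algorithm 1** (Estimation of $S_t$ at resolution $w$).

1. Set $m=\bar m$, $V=[n]$ and $L=H=\emptyset$.
2. While $m\ge C_0w$, do the following.
   - (a) Put $\theta=m/w$, $u=m/K$, $\tau=C_1\sqrt{pm}$, $\kappa=\lceil\theta^{1/4}\rceil$ and $\rho=m\theta^{-1/10}$.
   - (b) Solve (2.1). Give the items of $V$ the provisional ranks $|L|+1,\dots,|L|+|V|$ in increasing order of $g_i$.
   - (c) For each $c\in\{t-4u,t+4u\}$, define a set $T_c$. If $c+2u>n$, put $T_c=\emptyset$. If $c-2u<0$, put $T_c=V$. Otherwise let $R^-$ and $R^+$ be the items with provisional ranks in $(c-2u,c-u]$ and $(c+u,c+2u]$, solve (2.3), and put $T_c=\{i\in V:x_i\ge1/2\}$.
   - (d) Move $T_{t+4u}$ from $V$ to $H$. Move the remaining items of $V\setminus T_{t-4u}$ to $L$. Replace $m$ by $u$.
3. Return $\hat S_t(w)=H$.

**Algorithm 2** (Ranking).

1. For $t=1,\dots,n-1$, compute $\hat S_t(w)$ for all $w$ in the grid $\{1,K,K^2,\dots,\bar m\}$.
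2. Let $\hat w_t$ be the smallest grid point $w$ such that $|\hat S_t(w)\triangle\hat S_t(w')|\le16C_0w'$ for all grid points $w'\ge w$. Put $\hat S_t=\hat S_t(\hat w_t)$.
3. Let $\hat\pi$ rank the items in increasing order of $r_i=1+\#\{t:i\in\hat S_t\}$.

The only inputs are $Y$ and $p$. The procedure solves $O(n\log^2n)$ semidefinite programs, each with $O(n^2)$ variables.

## 3. Theoretical properties

### 3.1. Risk bound

We work under conditions weaker than (1.1). Let $n\ge2$, $p\in(0,1]$ and $\lambda\in(0,1/2]$, and let $k\ge0$ be an integer.

- **(A1)** The matrix $Y\in\{-1,0,1\}^{n\times n}$ is anti-symmetric, its entries above the diagonal are independent, and $\mathbb P(Y_{ij}\ne0)\le p$.
- **(A2)** $\mathbb EY_{ij}\ge2p\lambda$ whenever $\pi^*(i)-\pi^*(j)>k$.

Condition (A1) allows unequal sampling probabilities. Condition (A2) places no restriction on items whose ranks differ by at most $k$, so their preferences may even be cyclic. Model (1.1) satisfies both conditions with $k=0$. Define

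$$
w_0=k+\frac1{p\lambda^2}.
$$

**Theorem 3.1** (Risk of the ranking procedure). *Under (A1) and (A2), the output of Algorithm 2 satisfies*

$$
\max_{1\le t<n}\mathbb E|\hat S_t\triangle S_t|\le C\,(w_0\wedge n)
\qquad\text{and}\qquad
\mathbb E\,d_K(\hat\pi,\pi^*)\le C\,n\,(w_0\wedge n),
$$

*where $C$ is an absolute constant. In particular, $\hat\pi$ attains the rate (1.2) uniformly over model (1.1).*

The procedure uses neither $k$ nor $\lambda$. The bounds therefore hold for the best pair $(k,\lambda)$ that satisfies (A2).

**Remark 1** (Why no logarithm appears). In a window of width $m=\theta w$, program (2.1) locates each split with $O(m\theta^{-1/8})$ errors. This is too many for a final decision, but it supplies reference sets with a small fraction of wrong members. The constraint $\Xi\mathbf 1_R=0$ in (2.2) transfers the slack in a two-sample statistic onto those few members. As a result, a round creates only $O(w\theta^{-1/10})$ new errors. These form a geometric series dominated by the last round, even after allowing for the propagation of earlier errors.

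**Remark 2** (Computation and scope). The proofs are written for exact solutions. Relaxing every constraint by $\epsilon$ gives a polynomially bounded feasible set containing a ball of radius $\epsilon/\operatorname{poly}(n)$. The ellipsoid method then finds an $\epsilon$-optimal point in time polynomial in $n$ and $\log(1/\epsilon)$. This changes the bounds in Lemmas A.1 and A.2 by at most $\operatorname{poly}(n)\sqrt\epsilon$, since $1/(p\lambda)\le Kn$ in every round that we analyze. An inverse-polynomial $\epsilon$ is therefore enough.

The constants are large, and we make no claim of practical efficiency. The theorem concerns Kendall's tau distance and top sets. It does not give an optimal bound on the largest displacement of a single item.

### 3.2. Rate optimality

For $k=0$, the following bound is due to [14]. We include a short proof that covers every $k$.

**Proposition 3.2** (Lower bound). *Suppose that each pair is compared with probability $p$ and that $\lambda\le1/4$. For every estimator $\tilde\pi$, there are $\pi^*$ and $M$ satisfying (A2) such that*

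$$
\mathbb E\,d_K(\tilde\pi,\pi^*)\ge C^{-1}n\,(w_0\wedge n).
$$

## 4. Extensions

### 4.1. Adversarially modified comparisons

Consider an adversary who sees $\pi^*$ and all outcomes. The adversary may rewrite comparisons between close items at will, and may change any other comparison in favor of the better item.

**Corollary 4.1.** *Suppose $Y$ satisfies (A1) and (A2). Let $\tilde Y\in\{-1,0,1\}^{n\times n}$ be anti-symmetric, possibly depending on $Y$, with $\tilde Y_{ij}\ge Y_{ij}$ whenever $\pi^*(i)-\pi^*(j)>k$. Then Theorem 3.1 holds for the procedure applied to $\tilde Y$.*

### 4.2. Vanishing margins

Margins are often small for items of similar rank. The same estimator adapts to their decay.

**Corollary 4.2.** *Suppose each pair is compared with probability $p$. Let $\alpha>0$ and $0<\beta\le1/2$, and assume that $M_{ij}\ge\frac12+\beta\{(\pi^*(i)-\pi^*(j))/n\}^\alpha$ whenever $\pi^*(i)>\pi^*(j)$. Then*

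$$
\mathbb E\,d_K(\hat\pi,\pi^*)\le Cn^2(np\beta^2)^{-1/(2\alpha+1)}.
$$

### 4.3. Sampling with replacement

The second sampling scheme in [14] reduces to the first.

**Corollary 4.3.** *Suppose (1.1) holds and $N_0\le\binom n2$ independent comparisons are made on uniformly chosen pairs. Then a polynomial-time estimator has Kendall risk at most $Cn^3/(N_0\lambda^2)$.*

## Appendix A. Proofs

### A.1. Proof of main results

Except in the proof of Proposition 3.2, we name each item by its true rank, so that $S_t=(t,n]$. Put $\mu=2p\lambda$, $W=Y-\mathbb EY$ and $B=Y-W$. The only property of $B$ that we use is

$$
B_{ij}=-B_{ji}\ge\mu\qquad\text{if }i-j>k. \tag{A.1}
$$

**Proof of Theorem 3.1.** Fix $t$. For a power $m$ of $K$ with $w_0\le m\le\bar m$, let $u=m/K$, $\tau=C_1\sqrt{pm}$ and $I=(t-7m,t+7m]$. The four *reference intervals* are

$$
J_c^-=(c-2u,c-u],\qquad J_c^+=(c+u,c+2u],\qquad c\in\{t-4u,t+4u\}.
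$$

Let $\Omega_m$ be the event that some set $G\subset I$ satisfies

$$
|I\setminus G|\le\frac{w_0^2}{m},\qquad \|W_{G\times I}\|\le\tau,\qquad \Big|\sum_{j\in J}W_{ij}\Big|\le\frac{\mu u}{8} \tag{A.2}
$$

for all $i\in G$ and all four reference intervals $J$. By Lemma A.3, $\mathbb P(\Omega_m^c)\le C(w_0/m)^2$.

Steps 1–4 are deterministic. In them we fix $w\ge w_0$ and assume that $\Omega_m$ holds in every round of Algorithm 1.

*Step 1. The induction hypothesis.* At scale $m$, call an item $i$ *misplaced* if

$$
i\in L\text{ and }i>t-m,\qquad\text{or}\qquad i\in H\text{ and }i\le t+m,\qquad\text{or}\qquad i\in V\setminus I.
$$

Let $b$ be the number of misplaced items, and put $C_2=7+448C_1^2K^2$. We claim that, at every scale reached by the algorithm,

$$
b\le C_2w\theta^{-1/10},\qquad\theta=m/w. \tag{A.3}
$$

Initially $b=0$. We take $C_0\ge KC_2^{10}$. Every later scale has $\theta\ge C_0/K$, so (A.3) implies $b\le w$.

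Assume (A.3) at the start of a round, and take $G$ from (A.2). Since $\theta\ge C_0$, we have

$$
k\le w\le u,\qquad |V|\le15m,\qquad |V\setminus G|\le b+\frac w\theta\le2w,\qquad \frac\tau\mu\le C_1m\theta^{-1/2}.
$$

*Step 2. Accuracy of the reference sets.* Apply Lemma A.1 with $G\cap V$ in place of $G$. With $\kappa=\lceil\theta^{1/4}\rceil$, the preceding display gives $\Delta\le Cm\theta^{-1/8}$.

For an integer $z$ with $0\le z\le n$ and $|z-t|\le m$, let $F_z=V\cap(0,z]$. Let $\hat F_z$ be the set of items in $V$ with provisional rank at most $z$. We have

$$
|F_z|=z-|L|+|L\cap(z,n]|-|H\cap(0,z]|,
$$

and the last two sets consist of misplaced items. Also, $|\hat F_z|$ is the point of $[0,|V|]$ nearest to $z-|L|$. Hence the sizes of $F_z$ and $\hat F_z$ differ by at most $b$. The set $F_z$ consists of the truly lowest items of $V$, so Lemma A.1, applied to complements, gives

$$
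|\hat F_z\triangle F_z|\le2\Delta+b.
$$

Let $R$ be a reference set formed in step 2(c), and let $J$ be the corresponding reference interval. Then $|J|=u$. All items of $J\setminus V$ are misplaced, because $J\subset(t-m,t+m]$. Using the last display at both ends of $J$, we get $|R\triangle J|\le4\Delta+3b\le Cm\theta^{-1/8}$. We fix $C_0$ so large that, for $\theta\ge C_0$, this gives

$$
|R\triangle J|\le\rho=m\theta^{-1/10}\le u/5.
$$

Thus $R'=R\cap J$ satisfies

$$
|R\setminus R'|\le\rho,\qquad|J\setminus R'|\le\rho,\qquad|R'|\ge4u/5\ge4\rho. \tag{A.4}
$$

*Step 3. Accuracy of one split.* Fix $c\in\{t-4u,t+4u\}$. Call $i\in V$ a *mistake* if either $i\le c-3u$ and $i\in T_c$, or $i>c+3u$ and $i\notin T_c$. There are no mistakes in the two boundary cases of step 2(c), so suppose that (2.3) is solved. Define

$$
\eta=\frac{64\tau^2\rho}{\mu^2u^2}\le16C_1^2K^2\,w\theta^{-1/10}.
$$

For each of the two reference sets, (A.2) and (A.4) give

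$$
\sum_{i\in G}\Big(\sum_{j\in J\setminus R'}W_{ij}\Big)^2\le\tau^2\rho.
$$

So the inner sum exceeds $\mu u/8$ in absolute value for at most $\eta$ items $i\in G$. Remove these items from $G\cap V$, for both reference sets, and call the remainder $G_1$. Then

$$
f:=|V\setminus G_1|\le b+\frac w\theta+2\eta,\qquad
\Big|\sum_{j\in R'}W_{ij}\Big|\le\frac{\mu u}4\le\frac{\mu|R'|}2\quad\text{for }i\in G_1.
$$

Hence Lemma A.2 applies to every subset of $G_1$, with either reference set.

Since $k\le u$, (A.1) and Lemma A.2(i) show that the pair $(\mathbf 1_{G_1\cap(c,n]},\mathbf 1_{G_1\cap(0,c]})$ is feasible in (2.3). The optimal pair $(x,y)$ therefore satisfies

$$
\sum_{i\in V}(1-x_i-y_i)\le f.
$$

Put $A^-=G_1\cap(0,c-3u]$ and $A^+=G_1\cap(c+3u,n]$. By (A.1), (A.4) and Lemma A.2(ii),

$$
x(A^-)\le2\eta,\qquad y(A^+)\le2\eta.
$$

A mistake in $A^-$ has $x_i\ge1/2$, so there are at most $4\eta$ of them. A mistake in $A^+$ has $y_i+(1-x_i-y_i)>1/2$, so there are at most $4\eta+2f$ of them. Counting also the items outside $G_1$, the split makes at most $3f+8\eta$ mistakes.

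*Step 4. Completion of the induction.* Consider an item of $V$ that is a mistake for neither split. If it is moved to $H$, it exceeds $t+u$. If it is moved to $L$, it is at most $t-u$. If it stays in $V$, it lies in $(t-7u,t+7u]$. So it is not misplaced at scale $u$. Items that were correctly placed in $L$ or $H$ remain so. The new number of misplaced items is thus at most

$$
b+2(3f+8\eta)\le7b+\frac{6w}\theta+28\eta\le8C_2w\theta^{-1/10}=C_2w(\theta/K)^{-1/10},
$$

where the equality uses $K=8^{10}$. This proves (A.3).

At termination, $m<C_0w$. Every item of $H\triangle S_t$ is either misplaced or in $(t,t+7m]$. Therefore

$$
|\hat S_t(w)\triangle S_t|\le b+7m\le8C_0w. \tag{A.5}
$$

*Step 5. Choice of the resolution.* We may assume $w_0\le n$, since otherwise the theorem is trivial. Let $w^*$ be the smallest grid point such that $w^*\ge w_0$ and $\Omega_m$ holds at all grid points $m>w^*$. Then (A.5) holds at every grid point $w\ge w^*$.

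By the triangle inequality, $w^*$ passes the test in step 2 of Algorithm 2. Hence $\hat w_t\le w^*$, and

$$
|\hat S_t\triangle S_t|\le|\hat S_t(\hat w_t)\triangle\hat S_t(w^*)|+|\hat S_t(w^*)\triangle S_t|\le24C_0w^*.
$$

Either $w^*\le Kw_0$ or $\Omega_{w^*}$ fails. Summing over grid points gives

$$
\mathbb Ew^*\le Kw_0+\sum_{m\ge w_0}m\,\mathbb P(\Omega_m^c)\le Kw_0+C\sum_{m\ge w_0}\frac{w_0^2}m\le Cw_0.
$$

This proves the first bound.

*Step 6. From top sets to a permutation.* Since $\pi^*(i)=1+\#\{t:i\in S_t\}$, we have $\sum_i|r_i-\pi^*(i)|\le\sum_t|\hat S_t\triangle S_t|$. The sorted assignment $\hat\pi$ minimizes $\sum_i|r_i-\pi(i)|$ over permutations $\pi$. The Diaconis–Graham inequality [3] states that

$$
d_K(\pi,\pi')\le\sum_i|\pi(i)-\pi'(i)|\le2d_K(\pi,\pi'). \tag{A.6}
$$

It follows that $d_K(\hat\pi,\pi^*)\le2\sum_t|\hat S_t\triangle S_t|$. Taking expectations proves the second bound. ∎

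**Proof of Proposition 3.2.** For an integer $1\le s\le n/2$, form $\lfloor n/(2s)\rfloor$ blocks of $2s$ consecutive items. Match each item $i$ in the lower half of a block with $i+s$. There are at least $n/4$ matched pairs. Obtain $\pi^*$ from the identity by swapping the ranks within each matched pair, independently with probability $1/2$.

Suppose that changing one swap changes the law of the data by at most $D$ in Kullback–Leibler divergence. The two laws then satisfy $\int\min(d\mathbb P_0,d\mathbb P_1)\ge e^{-D}/2$ [18, Lemma 2.6]. The two possible ranks of a matched item differ by $s$, so its average absolute rank error is at least $se^{-D}/4$. By (A.6), the average Kendall risk is at least $nse^{-D}/32$.

First take $s=\lceil1/(p\lambda^2)\rceil\wedge\lfloor n/2\rfloor$, with all margins equal to $\lambda$. One swap reverses $2s-1$ pairs. Each contributes $2p\lambda\log\frac{1+2\lambda}{1-2\lambda}\le16p\lambda^2$ to the divergence, so we may take $D=64$.

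If $k\ge1$, also take $s=\lceil k/2\rceil\wedge\lfloor n/2\rfloor$, with margin zero inside blocks and $\lambda$ elsewhere. Then (A2) holds and $D=0$. The larger of the two bounds proves the proposition. ∎

**Proof of Corollaries 4.1–4.3.** For Corollary 4.1, keep $W=Y-\mathbb EY$ and put $B=\tilde Y-W$. Then (A.1) still holds and the events $\Omega_m$ are unchanged. The proof of Theorem 3.1 applies as written.

For Corollary 4.2, let $\delta=(np\beta^2)^{-1/(2\alpha+1)}$. We may assume $\delta<1$. Condition (A2) holds with $k=\lfloor n\delta\rfloor$ and $\lambda=\beta\delta^\alpha$, and then $w_0\le2n\delta$.

For Corollary 4.3, extend the sample to an infinite independent sequence and draw $N'\sim\operatorname{Poisson}(N_0/2)$. Among the first $N'$ comparisons, keep the first outcome for each pair. This produces model (1.1) with $p=1-e^{-N_0/(n(n-1))}\asymp N_0/n^2$. Apply Algorithm 2 if $N'\le N_0$, and return any permutation otherwise. The second case has probability at most $2/N_0$ by Chebyshev's inequality, so it adds at most $n^2/N_0$ to the risk. ∎

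### A.2. Proof of auxiliary lemmas

**Lemma A.1** (Scores of the learned kernel). *Let $Y=B+W$, where $B$ satisfies (A.1). Let $G\subset V$ satisfy $\|W_{G\times G}\|\le\tau$, and put $N=|V|$ and $q=|V\setminus G|$. Let $g$ be the scores obtained from (2.1). For $0\le s\le N$, let $S$ be the $s$ best items of $V$, and let $\hat S$ be the $s$ items with the largest scores. Then $|\hat S\triangle S|\le2\Delta$, where*

$$
\Delta^2=\frac{N^2}\kappa+3N(q+\kappa k)+\frac{4\kappa\tau N}\mu.
$$

**Proof.** *Step 1. Almost every pair receives full weight.* Divide $V$, in the true order, into $\kappa$ consecutive blocks of size at most $\lceil N/\kappa\rceil$. Remove from $G$ the $k$ best items of each block, or the whole block if it is smaller. Call the remainder $G'$. Let $P^\circ_{ij}=1$ if $i,j\in G'$ and $i$ lies in a higher block than $j$, and let $P^\circ_{ij}=0$ otherwise.

The matrix $P^\circ$ is a sum of at most $\kappa$ indicators of rectangles in $G\times G$. Hence $\|P^\circ\|_*\le\kappa N$, and $\Xi^\circ=-P^\circ\circ W$ has norm at most $\kappa\tau$. By (A.1), $P^\circ\circ Y+\Xi^\circ=P^\circ\circ B\ge0$. So $(P^\circ,\Xi^\circ)$ is feasible, and the optimal $P$ satisfies

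$$
\sum_{i,j\in V,\ i<j}(1-P_{ij}-P_{ji})\le\frac{N^2}\kappa+N(q+\kappa k). \tag{A.7}
$$

*Step 2. Little weight crosses a true split in the wrong direction.* Let $A=V\setminus S$ and $S'=S\cap G$. Obtain $A'$ from $A$ by removing its $k$ best items and all items outside $G$. Then $B\le-\mu$ on $A'\times S'$. Summing the constraint $P\circ Y+\Xi\ge0$ over this rectangle gives

$$
0\le-\mu P(A',S')+\|P\|_*\|W_{G\times G}\|+N\|\Xi\|\le-\mu P(A',S')+2\kappa\tau N.
$$

Thus $P(A,S)\le2\kappa\tau N/\mu+N(q+k)$. Together with (A.7), this yields

$$
h(S,A)=\sum_{i\in S,\,j\in A}(P_{ij}+P_{ji})-2P(A,S)\ge s(N-s)-\Delta^2.
$$

*Step 3. Cancellation.* The kernel $h$ is anti-symmetric and bounded by one. By (1.3),

$$
g(S)\ge s(N-s)-\Delta^2,\qquad g(F)\le|F|(N-|F|)\quad\text{for all }F\subset V.
$$

Let $a=|\hat S\setminus S|$. The sets $S\cap\hat S$ and $S\cup\hat S$ have sizes $s-a$ and $s+a$. Since $g(\hat S)\ge g(S)$,

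$$
2g(S)\le g(S\cap\hat S)+g(S\cup\hat S)\le2s(N-s)-2a^2.
$$

Hence $a\le\Delta$. ∎

**Lemma A.2** (Two-sample certificates). *Let $Y=B+W$. Let $R'\subset R$ satisfy $|R\setminus R'|\le\rho$ and $r:=|R'|\ge4\rho>0$. Let $A\subset V$ satisfy $\|W_{A\times R'}\|\le\tau$ and $|\sum_{j\in R'}W_{ij}|\le\mu r/2$ for all $i\in A$.*

*(i) If $\sigma B\ge\mu$ on $A\times R'$, then $\mathbf 1_A\in\mathcal C(\sigma,R)$.*

*(ii) If $\sigma B\le-\mu$ on $A\times R'$, then every $x\in\mathcal C(\sigma,R)$ satisfies $x(A)\le64\tau^2\rho/(\mu r)^2$.*

**Proof.** Multiplying $Y$, $B$ and $W$ by $\sigma$, we may assume $\sigma=1$.

(i) Put $x=\mathbf 1_A$ and $v=\mathbf 1_{R\setminus R'}$, and take $Q=xv^\top$, $U=xx^\top$ and $Z=vv^\top$. Let $\bar W_i=r^{-1}\sum_{j\in R'}W_{ij}$. Set $\Xi_{ij}=\bar W_i-W_{ij}$ on $A\times R'$ and $\Xi_{ij}=0$ elsewhere.

The rows of $\Xi$ sum to zero. Centering rows is multiplication by an orthogonal projection, so $\|\Xi\|\le\tau$. The rows outside $A$ vanish, and thus $\Xi\Xi^\top\preceq\tau^2\operatorname{diag}(x)$. The quantity $(x_i-Q_{ij})Y_{ij}+\Xi_{ij}$ equals $B_{ij}+\bar W_i\ge\mu/2$ on $A\times R'$ and is zero elsewhere. The other constraints in (2.2) follow directly from the choice of $Q$, $U$ and $Z$.

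(ii) Let $Q,\Xi,U,Z$ certify $x$, and write $a=x(A)$. Sum the first constraint in (2.2) over $A\times R'$. The sum has three parts.

The weights $x_i-Q_{ij}$ are nonnegative, and their total is at least $(r-\rho)a\ge3ra/4$. So the signal part satisfies

$$
\sum_{A\times R'}(x_i-Q_{ij})B_{ij}\le-\tfrac34\mu ra.
$$

A Gram factorization of the block matrix in (2.2) gives $\|Q_{A\times R'}\|_*\le(\operatorname{tr}U_{A\times A}\cdot\operatorname{tr}Z)^{1/2}\le\sqrt{a\rho}$. So the noise part satisfies

$$
\sum_{A\times R'}(x_i-Q_{ij})W_{ij}\le\tfrac12\mu ra+\tau\sqrt{a\rho}.
$$

Finally, because $\Xi$ has zero row sums,

$$
\Xi(A,R')=-\Xi(A,R\setminus R')\le\big(\mathbf 1_A^\top\Xi\Xi^\top\mathbf 1_A\big)^{1/2}\sqrt\rho\le\tau\sqrt{a\rho}.
$$

The three parts have a nonnegative total. Hence $\mu ra/4\le2\tau\sqrt{a\rho}$, which is the claim. ∎

### A.3. Lemma for the noise in a window

We use the following result of Le, Levina and Vershynin [10, Theorem 1.1].

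*Consider a graph on $\nu$ vertices with independent edges of probabilities $p_{ij}$ and adjacency matrix $A$. Let $d=\nu\max_{i,j}p_{ij}$. With probability at least $1-\nu^{-2}$, the following holds. If the edges incident to any set of at most $10\nu/d$ vertices are deleted, and the resulting graph has adjacency matrix $A'$ and maximal degree $d'$, then $\|A'-\mathbb EA\|\le C(\sqrt d+\sqrt{d'})$.*

**Lemma A.3** (Probability of $\Omega_m$). *Under (A1), there is an absolute constant $C_1$ such that $\mathbb P(\Omega_m^c)\le C(w_0/m)^2$ for every power $m\ge w_0$ of $K$.*

**Proof.** Put $\nu=30m$ and $d=\nu p$. Since $w_0\ge1/p$, we have $d\ge30m/w_0\ge30$.

*Step 1. Items with many comparisons.* For $i\in I$, let $D_i=\sum_{j\in I}|Y_{ij}|$, and call $i$ *heavy* if $D_i>2d$. This is a sum of independent Bernoulli variables with mean at most $14mp\le d/2$, so $\mathbb Ee^{D_i}\le e^d$. Therefore

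$$
\mathbb E\big[(1+D_i)\mathbf 1\{D_i>2d\}\big]\le C\,\mathbb E\,e^{D_i/4+3(D_i-2d)/4}\le Ce^{-d/2}. \tag{A.8}
$$

By Markov's inequality, there are at most $5\nu/d$ heavy items, except with probability $Cde^{-d/2}$.

*Step 2. The operator norm.* For $i,j\in I$, let $A^\pm_{ij}=\mathbf 1\{i<j,\ Y_{ij}=\pm1\}$. Then

$$
Y_{I\times I}=(A^+-A^-)-(A^+-A^-)^\top.
$$

Each of $A^+$ and $A^-$ has independent entries and defines a bipartite graph on two copies of $I$. Pad each graph to $\nu$ vertices. Join two of the added vertices with probability $p$, so that the largest edge probability is exactly $p$.

Delete the edges at both copies of every heavy item. The remaining degrees are at most $2d$. Let $Y'$ be $Y_{I\times I}$ with the heavy rows and columns set to zero. The cited theorem, applied to the two graphs, gives an absolute constant $C_1$ such that

$$
\|Y'-\mathbb EY_{I\times I}\|\le C_1\sqrt{pm}=\tau, \tag{A.9}
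$$

except with probability $2\nu^{-2}+Cde^{-d/2}\le C(w_0/m)^2$.

*Step 3. The set $G$.* Remove from $I$ the heavy items, the items compared with a heavy item, and the items that violate the last inequality of (A.2) for some reference interval. Call the remainder $G$. The rows of $Y'$ and $Y_{I\times I}$ indexed by $G$ agree. Hence (A.9) implies $\|W_{G\times I}\|\le\tau$.

It remains to bound $|I\setminus G|$. Each sum $\sum_{j\in J}W_{ij}$ has at most $u$ independent centered terms, bounded by $2$ and with variances at most $p$. By Bernstein's inequality, its absolute value exceeds $\mu u/8=p\lambda u/4$ with probability at most $2e^{-p\lambda^2u/C}$. Together with (A.8), this gives

$$
\mathbb E|I\setminus G|\le Cm\,e^{-m/(Cw_0)}.
$$

By Markov's inequality,

$$
\mathbb P\big(|I\setminus G|>w_0^2/m\big)\le C(m/w_0)^2e^{-m/(Cw_0)}\le C(w_0/m)^2.
$$

Combining this with the failure probability of (A.9) proves the lemma. ∎

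## References

[1] M. Braverman and E. Mossel (2008). Noisy sorting without resampling. *Proc. SODA*.

[2] D. Coppersmith, L. Fleischer and A. Rudra (2006). Ordering by weighted number of wins gives a good ranking for weighted tournaments. *Proc. SODA*.

[3] P. Diaconis and R. L. Graham (1977). Spearman's footrule as a measure of disarray. *J. Roy. Statist. Soc. Ser. B* **39**, 262–268.

[4] U. Feige and J. Kilian (2001). Heuristics for semirandom graph problems. *J. Comput. System Sci.* **63**, 639–671.

[5] R. W. Floyd and R. L. Rivest (1975). Expected time bounds for selection. *Comm. ACM* **18**, 165–172.

[6] B. Geissmann, S. Leucci, C.-H. Liu and P. Penna (2019). Optimal sorting with persistent comparison errors. *Proc. ESA*.

[7] M. Graf, A. Carpentier and N. Verzelen (2024). Optimal level set estimation for non-parametric tournament and crowdsourcing problems. arXiv:2408.15356.

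[8] E. Hazan, S. Kale and S. Shalev-Shwartz (2012). Near-optimal algorithms for online matrix prediction. *Proc. COLT*.

[9] H. G. Landau (1953). On dominance relations and the structure of animal societies III. *Bull. Math. Biophys.* **15**, 143–148.

[10] C. M. Le, E. Levina and R. Vershynin (2017). Concentration and regularization of random graphs. *Random Structures Algorithms* **51**, 538–561.

[11] O. V. Lepskii (1990). On a problem of adaptive estimation in Gaussian white noise. *Theory Probab. Appl.* **35**, 454–466.

[12] A. Liu and A. Moitra (2020). Better algorithms for estimating non-parametric models in crowd-sourcing and rank aggregation. *Proc. COLT*, PMLR **125**, 2780–2829.

[13] K. Makarychev, Y. Makarychev and A. Vijayaraghavan (2013). Sorting noisy data with partial information. *Proc. ITCS*.

[14] C. Mao, J. Weed and P. Rigollet (2018). Minimax rates and efficient algorithms for noisy sorting. *Proc. ALT*, PMLR **83**.

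[15] E. Pilliat, A. Carpentier and N. Verzelen (2023). Optimal rates for ranking a permuted isotonic matrix in polynomial time. arXiv:2310.01133.

[16] N. B. Shah, S. Balakrishnan, A. Guntuboyina and M. J. Wainwright (2015). Stochastically transitive models for pairwise comparisons: statistical and computational issues. arXiv:1510.05610.

[17] J. Steinhardt, M. Charikar and G. Valiant (2018). Resilience: a criterion for learning in the presence of arbitrary outliers. *Proc. ITCS*.

[18] A. B. Tsybakov (2009). *Introduction to Nonparametric Estimation*. Springer.

[19] M. Yu and X. Chen (2019). A robust bootstrap change point test for high-dimensional location parameter. arXiv:1904.03372.
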